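\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\eps{\varepsilon}
\def\cM{\mathcal{M}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{Hodge Isospectral Three-Manifolds with \\ Different Local Geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study whether the spectra of the Hodge Laplacians of a closed manifold determine its local geometry. We show that they do not, already in dimension three: every flat metric on the three-torus is a limit of pairs of real-analytic metrics which are isospectral on $p$-forms for all $p$, and are nowhere locally isometric. These metrics stay isospectral after twisting by any flat Hermitian bundle. We also construct two metrics on $S^2\times S^1$ which are isospectral on $p$-forms for all $p$, exactly one of which has positive scalar curvature.
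\end{abstract}

\section{Introduction and Main Results}\label{sec:intro}

A central question of spectral geometry is how much of a closed Riemannian manifold can be recovered from the eigenvalues of its Laplacian. For almost thirty years after Milnor's first example~\cite{Mil}, all known isospectral closed manifolds had a common Riemannian cover, and thus differed only globally. Gordon~\cite{G1} then showed that the spectrum on functions does not determine even the local geometry. Many such examples have been found since. The smallest dimension among them is four, and was reached by Schueth~\cite{S2} in 2001.

A manifold of dimension $n$ has more spectral data to offer, namely the eigenvalues of the Hodge Laplacian $d\delta+\delta d$ on $p$-forms, for $0\le p\le n$. These carry additional local information. For example, they decide whether the metric is Einstein, and whether its scalar or sectional curvature is constant~\cite{Pat}. They also distinguish between some of the locally different manifolds which are isospectral on functions (see Section~\ref{sec:history} below). This leads to a natural problem: {\it do the spectra on forms of all degrees, taken together, determine the local geometry?} In this paper we answer it in the negative in every dimension $n\ge 3$. We use the following terminology.

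\begin{definition}
Two closed Riemannian manifolds are ``Hodge isospectral'' if, for every $p$, their Hodge Laplacians on $p$-forms have the same eigenvalues with the same multiplicities. They are ``nowhere locally isometric'' if no non-empty open subset of one is isometric to an open subset of the other.
\end{definition}

Our main result concerns the three-torus.

\begin{theorem}\label{thm:main}
Let $g_0$ be a flat metric on $T^3$. There are real-analytic metrics $g_+^\eps$ and $g_-^\eps$ on $T^3$, converging to $g_0$ in the $C^\infty$-topology as $\eps\to0$, such that for all sufficiently small $\eps>0$:
\begin{itemize}
\item[(i)] $g_+^\eps$ and $g_-^\eps$ are Hodge isospectral. The same holds for forms with coefficients in any flat Hermitian vector bundle, and hence for the lifts of the two metrics to any finite cover.
\item[(ii)] The scalar curvatures of $g_+^\eps$ and $g_-^\eps$ have different maxima, and the two metrics are nowhere locally isometric.
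\end{itemize}
\end{theorem}

\begin{remark}\label{rmk:explicit}{\rm
The metrics are explicit. For instance, on $\R^3/2\pi\Z^3$ with coordinates $(t,x,y)$, put $z=x+iy$ and $w=\eps\,(1+(1+i)\cos t)\,e^{ix}$. Then
$$
g_\pm=(1-|\beta_\pm|^2)\,dt^2+|dz|^2-\re(\bar\beta_\pm\,dz^2),\qquad
\beta_+=\tfrac i2+w,\quad \beta_-=\tfrac i2+\bar w,
$$
is a Hodge isospectral pair. By Lemma~\ref{lem:variation} below, the maxima of the two scalar curvatures are $\frac49\sqrt{229}\,\eps+O(\eps^2)$ and $\frac49\sqrt{277}\,\eps+O(\eps^2)$.}
\end{remark}

\begin{corollary}\label{cor:all-dim}
For every $n\ge3$, the torus $T^n$ carries two real-analytic metrics which are Hodge isospectral and nowhere locally isometric.
\end{corollary}

The construction also applies to certain manifolds in which the tori $\{t={\rm const}\}$ collapse to circles. There it shows that the Hodge spectra do not detect whether the scalar curvature is positive.

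\begin{theorem}\label{thm:psc}
There are two Hodge isospectral metrics on $S^2\times S^1$ such that the scalar curvature of one is everywhere positive, while that of the other takes negative values.
\end{theorem}

The idea of the proof is as follows. In dimension three the Hodge spectra are determined by the Laplacian on functions and by the operator $\curl=*d$ on $1$-forms. We choose the metrics so that, in Fourier series, each of the two eigenvalue equations links the unknowns along a chain, as a Jacobi matrix does. Passing from $g_+$ to $g_-$ replaces certain coefficients along the chain by their complex conjugates. Since a chain has no cycles, this can be undone by multiplying the unknowns by suitable phases. These phases depend on the eigenvalue, which is what allows the two metrics to have different volume forms. The method says nothing about surfaces, for which the problem remains open as far as we know.

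\medskip
\noindent{\bf Notations:} Manifolds are connected, and ``smooth'' means $C^\infty$. Functions and forms are complex-valued, and $d$ and $*$ are complex-linear. We write $\Delta_g$ for the non-negative Laplacian on functions, and $R_g$ for the scalar curvature. The space $\R^3$ has coordinates $(t,x,y)$ and orientation $dt\wedge dx\wedge dy$, and $z=x+iy$. A prime denotes the derivative in $t$. Objects associated with $g_\pm$ carry the subscript $\pm$.

\medskip
\noindent{\bf Organization of the paper:} Section~\ref{sec:prelim} reviews earlier work, reduces the Hodge spectra to two eigenvalue problems, and introduces our metrics. In Section~\ref{sec:spectra} we match the solutions of these problems for $g_+$ and $g_-$. In Section~\ref{sec:non-isometry} we compare the scalar curvatures, and prove Theorem~\ref{thm:main} and Corollary~\ref{cor:all-dim}. Section~\ref{sec:psc} contains the proof of Theorem~\ref{thm:psc}.

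\section{Preliminaries and Background}\label{sec:prelim}

\subsection{Some Historical Background}\label{sec:history}

The classical examples of Milnor~\cite{Mil}, Vign\'eras~\cite{Vi}, Gordon--Wilson~\cite{GW}, and Sunada~\cite{Sun} are Hodge isospectral, but each pair consists of two quotients of one manifold. The same is true of the lens spaces of Lauret, Miatello, and Rossetti~\cite{LMR}, which are Hodge isospectral without being isospectral for all natural operators. We refer to~\cite{G3} for a survey.

Isospectral manifolds with different local geometry were first constructed by Szab\'o~\cite{Sz}, with boundary, and by Gordon~\cite{G1}, without. Most later examples come from the {\it torus action method}, in which one decomposes the functions under a torus of isometries, and matches the components by maps which depend on the weight. It has produced deformations which change the maximum of the scalar curvature~\cite{GGSWW}, simply connected examples~\cite{S1}, and examples on spheres~\cite{G2,S3}. Further examples come from the extension of Sunada's method to compact Lie groups~\cite{Sut,AYY}. All these results concern the spectrum on functions, and in Section 5 of~\cite{S1} Schueth proved that her families are {\it not} isospectral on $1$-forms.

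The work closest to ours is Schueth's construction~\cite{S2} of locally different isospectral metrics on $S^2\times T^2$. She explains there (Section 2.1) that the torus action method cannot give such examples in dimension less than four. We know of no published example of locally different isospectral manifolds in dimension three, even on functions, and of none in any dimension which has been shown to be Hodge isospectral.

We borrow two ideas from this literature: to match Fourier components one at a time, and to tell metrics apart by the extrema of their scalar curvature, as in~\cite{GGSWW}. We also use the standard fact that the phases of the off-diagonal entries of a Jacobi matrix can be changed by a diagonal unitary matrix (cf.~\cite{Te}).

\subsection{The Hodge Laplacian in Dimension Three}

Let $(M,g)$ be an oriented three-manifold, and let $E$ be a flat Hermitian line bundle over $M$. For $\lambda\in\R$ we consider the following spaces of smooth $E$-valued functions and $1$-forms:
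$$
F_\lambda(g)=\{u:\ \Delta_g u=\lambda u\},\qquad
C_\lambda(g)=\{\alpha:\ {*d\alpha}=\lambda\alpha\}.
$$
The next lemma is standard (see e.g.,~\cite{Bar} for the spectral theory of $\curl$).

\begin{lemma}\label{lem:reduction}
Let $M$ be closed. Suppose that two metrics $g_\pm$ satisfy $\dim F_\lambda(g_+)=\dim F_\lambda(g_-)$ and $\dim C_\lambda(g_+)=\dim C_{-\lambda}(g_-)$ for all $\lambda\ne0$. Then they are isospectral on $E$-valued $p$-forms for all $p$.
\end{lemma}

\begin{proof}[{\bf Proof of Lemma~\ref{lem:reduction}}]
The multiplicity of the eigenvalue zero is $\dim H^p(M;E)$, which does not depend on the metric. The Hodge star intertwines the Laplacians in degrees $p$ and $3-p$, so only $p=1$ needs an argument. For $\lambda>0$, the $\lambda^2$-eigenspace on $1$-forms is the sum of its exact and coexact parts. The exact part is $dF_{\lambda^2}\simeq F_{\lambda^2}$. The coexact part is preserved by the symmetric operator $*d$, whose square there is $\lambda^2$. Hence it equals $C_\lambda\oplus C_{-\lambda}$.
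\end{proof}

Both eigenvalue problems are conveniently written in terms of the density $\rho=\sqrt{\det g}$ and the matrix $\sigma=\rho\,g^{-1}$. Let $A=(A_0,A_1,A_2)$ be the components of $\alpha=A_0\,dt+A_1\,dx+A_2\,dy$, and let $\nabla\times$ be the Euclidean curl. Then
\begin{equation}\label{eq:coordinates}
\rho\,\Delta_g u=-\partial_j(\sigma^{jl}\partial_l u),\qquad\qquad
*d\alpha=\lambda\alpha\iff\nabla\times A=\lambda\,\sigma A.
\end{equation}
Note that $\det\sigma=\rho$ in dimension three, so that $\sigma$ determines $g$.

\subsection{Conjugate Pairs of Metrics}

Given a real function $\tau$ and a complex function $\beta=\beta_1+i\beta_2$ with $\tau>|\beta|$, set
$$
g(\tau,\beta)=(\tau^2-|\beta|^2)\,dt^2+\tau\,|dz|^2-\re(\bar\beta\,dz^2).
$$
The $(x,y)$-block of this metric has determinant $\tau^2-|\beta|^2$, and therefore
\begin{equation}\label{eq:sigma}
\rho=\tau^2-|\beta|^2,\qquad
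\sigma=\begin{pmatrix}1&0&0\\0&\tau+\beta_1&\beta_2\\0&\beta_2&\tau-\beta_1\end{pmatrix}.
\end{equation}
In what follows $N=\R^3/\Lambda$, where $\Lambda$ is either a lattice in $\R^3$, or a lattice in the $(x,y)$-plane.

\begin{definition}[{\bf Conjugate Pair}]
Let $c\in\C$, and let $\tau:\R\to\R$ and $f:\R\to\C$ be smooth, with $\tau>|c|+|f|$. Assume that $\tau(t)$ and $w=f(t)e^{ix}$ are $\Lambda$-invariant. The ``conjugate pair'' associated with $(\tau,c,f)$ consists of the following metrics on $N$:
$$
g_+=g(\tau,c+w),\qquad g_-=g(\tau,c+\bar w).
$$
\end{definition}

When $c$ is real, the reflection $y\mapsto-y$ of $\R^3$ takes $g_+$ to $g_-$. Our examples will have $c\notin\R$.

\subsection{Fourier Multipliers}

A flat Hermitian line bundle $E$ over $N$ is given by a character $\gamma:\Lambda\to U(1)$, and its sections are the functions on $\R^3$ with $u(X+Y)=\gamma(Y)u(X)$ for all $Y\in\Lambda$. Such a section has a Fourier expansion whose terms have the form $u_{k,s}(t)\,e^{i(kx+sy)}$. We put $\kappa=k+is$. For any function $m:\C\to\C$ of at most polynomial growth, we denote by $m(\kappa)$, or simply by $m$, the operator which multiplies each term by $m(k+is)$. For example,
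$$
\kappa=-i\partial_x+\partial_y,\qquad \bar\kappa=-i\partial_x-\partial_y.
$$
No continuity of $m$ is needed. These operators preserve smoothness, and they commute with each other, with $\partial_t$, and with $\Lambda$-invariant functions of $t$. Since multiplication by $w$ raises $k$ by one, we have the operator identities
\begin{equation}\label{eq:shift}
m(\kappa)\,w=w\,m(\kappa+1),\qquad m(\kappa+1)\,\bar w=\bar w\,m(\kappa).
\end{equation}

The phases mentioned in the introduction are provided by the next lemma.

\begin{lemma}\label{lem:phase}
For every function $b:\C\to\C$ there is $\omega:\C\to U(1)$ such that, with $\omega_1(\kappa):=\omega(\kappa+1)$,
\begin{equation}\label{eq:phase}
\omega_1\,\bar b=\omega\,b.
\end{equation}
Moreover, one can arrange that $\omega_1(\kappa)=-\omega(\kappa)$ whenever $b(\kappa)\in i\R$.
\end{lemma}

\begin{proof}[{\bf Proof of Lemma~\ref{lem:phase}}]
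Let $\theta=b/\bar b$ where $b\neq0$, and $\theta=-1$ where $b=0$. Set $\omega=1$ on the strip $0\le\re\kappa<1$, and extend it in both directions by $\omega(\kappa+1)=\theta(\kappa)\,\omega(\kappa)$.
\end{proof}

\section{Equality of the Spectra}\label{sec:spectra}

Throughout this section $g_\pm$ is a conjugate pair on $N$, and $E$ is a flat Hermitian line bundle. We construct explicit isomorphisms between the spaces which appear in Lemma~\ref{lem:reduction}.

\subsection{The Case of Functions}

\begin{proposition}\label{prop:functions}
For every $\lambda\in\R$ there is $\omega:\C\to U(1)$ such that $u\mapsto\omega(\kappa)u$ is an isomorphism from $F_\lambda(g_+)$ onto $F_\lambda(g_-)$.
\end{proposition}

\begin{proof}[{\bf Proof of Proposition~\ref{prop:functions}}]
By \eqref{eq:coordinates} and \eqref{eq:sigma}, and since $\tau$ depends only on $t$, the Laplacian of $g(\tau,\beta)$ satisfies
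$$
\rho\,\Delta=-\partial_t^2+\tau|\kappa|^2+\tfrac12\bigl(\bar\kappa\,\beta\,\bar\kappa+\kappa\,\bar\beta\,\kappa\bigr).
$$
Put $\rho_*=\tau^2-|c|^2-|f|^2$, which is a function of $t$ alone. Then
$$
\rho_+=\rho_*-\bar c\,w-c\,\bar w,\qquad \rho_-=\rho_*-c\,w-\bar c\,\bar w.
$$
From \eqref{eq:shift} we get $\kappa w\kappa=w\,\kappa(\kappa+1)$ and $\kappa\bar w\kappa=\kappa(\kappa+1)\,\bar w$, and the same identities with $\bar\kappa$ in place of $\kappa$. Hence, setting
$$
\mu(\kappa)=\kappa(\kappa+1)+2\lambda c,\qquad
H=-\partial_t^2+\tau|\kappa|^2+\re(\bar c\kappa^2)-\lambda\rho_*,
$$
we obtain
\begin{align*}
\rho_+(\Delta_+-\lambda)&=H+\tfrac12\,(w\,\bar\mu+\mu\,\bar w),\\
\rho_-(\Delta_--\lambda)&=H+\tfrac12\,(w\,\mu+\bar\mu\,\bar w).
\end{align*}
Let $\omega$ be given by Lemma~\ref{lem:phase} for $b=\mu$. It commutes with $H$, and by \eqref{eq:shift} and \eqref{eq:phase},
$$
\omega\,w\,\bar\mu=w\,\omega_1\bar\mu=w\,\mu\,\omega,\qquad
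\omega\,\mu\,\bar w=\bar\mu\,\omega_1\,\bar w=\bar\mu\,\bar w\,\omega.
$$
Thus $\omega\circ\rho_+(\Delta_+-\lambda)=\rho_-(\Delta_--\lambda)\circ\omega$. As $\omega$ is invertible on smooth sections, and $\rho_\pm>0$, the proposition follows.
\end{proof}

\subsection{The Case of Curl}

It turns out that the same two metrics can be matched on coexact $1$-forms. The isomorphism now exchanges two components of the form, and reverses the sign of the eigenvalue. For a $1$-form with components $(A_0,A_1,A_2)$ we write
$$
P=A_1+iA_2,\qquad Q=A_1-iA_2.
$$
Since forms are complex-valued, $P$ and $Q$ are independent unknowns.

\begin{lemma}\label{lem:system}
Let $\lambda\neq0$. The equation $*d\alpha=\lambda\alpha$ for the metric $g(\tau,\beta)$ is equivalent to $2\lambda A_0=\bar\kappa P-\kappa Q$ together with
\begin{equation}\label{eq:system}
\begin{aligned}
i\,\partial_tP&=\Bigl(\lambda\tau-\frac{|\kappa|^2}{2\lambda}\Bigr)P+\Bigl(\lambda\beta+\frac{\kappa^2}{2\lambda}\Bigr)Q,\\
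-i\,\partial_tQ&=\Bigl(\lambda\tau-\frac{|\kappa|^2}{2\lambda}\Bigr)Q+\Bigl(\lambda\bar\beta+\frac{\bar\kappa^2}{2\lambda}\Bigr)P.
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}[{\bf Proof of Lemma~\ref{lem:system}}]
By \eqref{eq:coordinates} and \eqref{eq:sigma}, the equation reads
\begin{align*}
\partial_xA_2-\partial_yA_1&=\lambda A_0,\\
\partial_yA_0-\partial_tA_2&=\lambda\bigl((\tau+\beta_1)A_1+\beta_2A_2\bigr),\\
\partial_tA_1-\partial_xA_0&=\lambda\bigl(\beta_2A_1+(\tau-\beta_1)A_2\bigr).
\end{align*}
The first line is $\bar\kappa P-\kappa Q=2\lambda A_0$. Adding $\pm i$ times the third line to the second gives
$$
i\,\partial_tP+\kappa A_0=\lambda(\tau P+\beta Q),\qquad
-i\,\partial_tQ-\bar\kappa A_0=\lambda(\tau Q+\bar\beta P).
$$
Substituting the expression for $A_0$ yields \eqref{eq:system}.
\end{proof}

In particular, an element of $C_\lambda$ is the same thing as a solution $(P,Q)$ of \eqref{eq:system}.

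\begin{proposition}\label{prop:curl}
Let $\lambda\ne0$, and let $\omega$ be given by Lemma~\ref{lem:phase} for $b(\kappa)=\lambda c+\kappa^2/(2\lambda)$. Then
\begin{equation}\label{eq:map}
(P,Q)\longmapsto(\tilde P,\tilde Q)=(\omega_1Q,\ \omega P)
\end{equation}
is an isomorphism from $C_\lambda(g_+)$ onto $C_{-\lambda}(g_-)$.
\end{proposition}

\begin{proof}[{\bf Proof of Proposition~\ref{prop:curl}}]
Put $a=\lambda\tau-|\kappa|^2/(2\lambda)$. By Lemma~\ref{lem:system}, the space $C_\lambda(g_+)$ is described by
\begin{equation}\label{eq:plus}
i\,\partial_tP=aP+b\,Q+\lambda wQ,\qquad
-i\,\partial_tQ=aQ+\bar b\,P+\lambda\bar wP.
\end{equation}
To describe $C_{-\lambda}(g_-)$ we must exchange $w$ with $\bar w$, and replace $\lambda$ by $-\lambda$, which changes the signs of both right-hand sides. Listing the two equations in the opposite order, we get
\begin{equation}\label{eq:minus}
i\,\partial_t\tilde Q=a\tilde Q+\bar b\,\tilde P+\lambda w\tilde P,\qquad
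-i\,\partial_t\tilde P=a\tilde P+b\,\tilde Q+\lambda\bar w\tilde Q.
\end{equation}
Apply $\omega$ to the first equation in \eqref{eq:plus}. Since $\omega b=\bar b\,\omega_1$ and $\omega\,w=w\,\omega_1$, the result is the first equation in \eqref{eq:minus} for the pair \eqref{eq:map}. Similarly, apply $\omega_1$ to the second equation in \eqref{eq:plus}. Since $\omega_1\bar b=b\,\omega$ and $\omega_1\bar w=\bar w\,\omega$, the result is the second equation in \eqref{eq:minus}. Both steps are reversible, and the proof is complete.
\end{proof}

Every flat Hermitian bundle over a torus is a sum of flat line bundles, since the fundamental group is abelian. Thus Lemma~\ref{lem:reduction} and Propositions~\ref{prop:functions} and~\ref{prop:curl} give the following.

\begin{corollary}\label{cor:torus}
If $\Lambda$ is a lattice in $\R^3$, then the two metrics of any conjugate pair are isospectral on $p$-forms with coefficients in any flat Hermitian bundle, for all $p$.
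\end{corollary}

\section{Non-existence of a Local Isometry}\label{sec:non-isometry}

In this section we show that the two metrics of a conjugate pair can be distinguished by their scalar curvature, and prove Theorem~\ref{thm:main}.

\subsection{The Scalar Curvature near a Flat Metric}

Fix constants $\tau_0>|c|$, and consider the flat metric $g_0=g(\tau_0,c)$. Set $\rho_0=\tau_0^2-|c|^2$ and $\nu=\tau_0+\re c$, both of which are positive. For a function $\phi$ of $t$, define
$$
\cM_+\phi=\rho_0\phi+2\bar c\,(\phi''-\nu\phi),\qquad
\cM_-\phi=\rho_0\phi+2c\,(\phi''-\nu\phi).
$$

\begin{lemma}\label{lem:variation}
Let $g_\pm$ be the conjugate pair associated with $(\tau,c,\eps\phi)$, where $\tau$ depends smoothly on $(\eps,t)$ and $\tau^2=\tau_0^2+\eps\psi(t)+O(\eps^2)$. Then, uniformly on compact sets,
$$
R_\pm=\eps\,\rho_0^{-2}\bigl(\re(e^{ix}\cM_\pm\phi)-\psi''\bigr)+O(\eps^2).
$$
\end{lemma}

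\begin{proof}[{\bf Proof of Lemma~\ref{lem:variation}}]
Denote by a dot the derivative in $\eps$ at $\eps=0$. At a metric $g_0$ with constant coefficients, the first variation of the scalar curvature is (Theorem 1.174 in~\cite{Bes})
$$
\dot R=\partial_j\partial_l h^{jl}-g_0^{jl}\,\partial_j\partial_l\tr_{g_0}h,
$$
where $h=\dot g$, and indices are raised by $g_0$. Differentiating $g^{-1}=\sigma/\rho$ and $\sqrt{\det g}=\rho$ gives
$$
h^{jl}=-\rho_0^{-1}\dot\sigma^{jl}+\rho_0^{-2}\dot\rho\,\sigma_0^{jl},\qquad \tr_{g_0}h=2\dot\rho/\rho_0 .
$$
Consequently, $\dot R=-\rho_0^{-1}\partial_j\partial_l\dot\sigma^{jl}-\rho_0^{-2}\sigma_0^{jl}\partial_j\partial_l\dot\rho$. Nothing depends on $y$, so by \eqref{eq:sigma},
$$
\dot R=-\rho_0^{-1}\partial_x^2\dot\beta_1-\rho_0^{-2}(\partial_t^2+\nu\,\partial_x^2)\dot\rho.
$$
For both metrics $\dot\beta_1=\re(\phi e^{ix})$, whereas $\dot\rho_+=\psi-2\re(\bar c\,\phi e^{ix})$ and $\dot\rho_-=\psi-2\re(c\,\phi e^{ix})$. Substituting these gives the formula.
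\end{proof}

The operators $\cM_+$ and $\cM_-$ have complex conjugate symbols, so they cannot be told apart by $L^2$-norms. We now check that the supremum norm does distinguish them.

\begin{lemma}\label{lem:profile}
Assume that $c\notin\R$. Let $\xi_n=\xi_0+n\ell$, $n\in\Z$, where $\xi_0\in\R$ and $\ell>0$. There is a finite linear combination $\phi$ of the functions $e^{i\xi_nt}$ such that
$$
\max|\cM_-\phi|<\max|\cM_+\phi|=|\cM_+\phi(0)|=3 .
$$
\end{lemma}

\begin{proof}[{\bf Proof of Lemma~\ref{lem:profile}}]
The operators $\cM_+$ and $\cM_-$ multiply $e^{i\xi_nt}$ by $m_n$ and $\bar m_n$, respectively, where
$$
m_n=\rho_0-2\bar c\,(\xi_n^2+\nu).
$$
Note that $m_n/\bar c$ is never real. Hence $m_n\ne0$, and the unit complex numbers $\theta_n=\bar m_n/m_n$ are all different from $c/\bar c$. On the other hand, $\theta_n\to c/\bar c$ as $n\to\infty$. A convergent geometric progression on the unit circle is constant, so $(\theta_n)$ is not a geometric progression. Choose $n$ with $\theta_{n-1}\theta_{n+1}\neq\theta_n^2$, and let
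$$
\phi=\sum_{j=n-1}^{n+1}\frac{e^{i\xi_jt}}{m_j}.
$$
Then $|\cM_+\phi|=|1+2\cos\ell t|$, while
$$
|\cM_-\phi|=|\theta_{n-1}e^{-i\ell t}+\theta_n+\theta_{n+1}e^{i\ell t}|.
$$
This periodic function can reach the value $3$ only at a point where the three summands coincide, and this would force $\theta_{n-1}\theta_{n+1}=\theta_n^2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

We shall use Myers' extension theorem (Corollary 6.4 in Chapter VI of~\cite{KN}): an isometry between connected open subsets of two complete, simply connected, real-analytic Riemannian manifolds extends to a global isometry. It implies that two closed real-analytic manifolds whose scalar curvatures have different maxima are nowhere locally isometric.

\begin{proof}[{\bf Proof of Theorem~\ref{thm:main}}]
Write the flat torus as $\R^3/\Lambda$, with $g_0$ translation invariant. We first choose suitable linear coordinates. Let $p_1,p_2$ be independent linear functions which map $\Lambda$ into $2\pi\Z$. Put $t=p_1/\ell$, with $\ell>0$ to be chosen, and $x=p_2-\xi_0t$, where $\xi_0$ is such that $dx\perp dt$. Let $y$ be a linear function such that $dy\perp dt$, and $dy$ is neither parallel nor orthogonal to $dx$. Multiplying $t$ by a positive constant multiplies $\sigma^{tt}$ by the same constant and does not affect $x$, so we may fix $\ell$ by requiring $\sigma^{tt}=1$. Then $\sigma$ has the form \eqref{eq:sigma}, that is, $g_0=g(\tau_0,c)$ for some constants $\tau_0>|c|$. Moreover, $\im c=\sigma^{xy}\neq0$.

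The functions $e^{i(\xi_0+n\ell)t}e^{ix}=e^{i(p_2+np_1)}$ are $\Lambda$-invariant. Thus, if $\phi$ is given by Lemma~\ref{lem:profile}, then for small $\eps$ the triple $(\tau_0,c,\eps\phi)$ defines a conjugate pair $g_\pm^\eps$ on the torus. These metrics are real-analytic and converge to $g_0$.

Assertion (i) is Corollary~\ref{cor:torus}. For the statement about covers, recall that forms on a finite cover are forms with coefficients in the associated flat permutation bundle. To prove (ii), apply Lemma~\ref{lem:variation} with $\psi=0$, and maximize first over $x$ and then over $t$. This gives
$$
\max R_\pm=\eps\,\rho_0^{-2}\max|\cM_\pm\phi|+O(\eps^2).
$$
Hence $\max R_-<\max R_+$ for all small $\eps>0$, and Myers' theorem completes the proof.
\end{proof}

\begin{proof}[{\bf Proof of Corollary~\ref{cor:all-dim}}]
Take the products of $g_\pm^\eps$ with a fixed flat torus of dimension $n-3$. The Hodge spectra of a product are determined by those of its factors, and the maxima of the scalar curvatures are unchanged.
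\end{proof}

\section{The Sign of the Scalar Curvature}\label{sec:psc}

In this section we prove Theorem~\ref{thm:psc}. We take $c=i$, write $x=\zeta+\eta$ and $y=\zeta-\eta$, and let $\Lambda$ be the lattice in the $(x,y)$-plane for which $\zeta$ and $\eta$ are defined modulo $2\pi$. We consider conjugate pairs on $N=\R\times T^2$ in which $f$ has compact support, and
\begin{equation}\label{eq:ends}
\tau^2=1+e^{-v(t)},\qquad v(t)=2\log\cosh t+{\rm const}\quad\text{for large }|t|.
\end{equation}
Off the support of $f$, both metrics equal
\begin{equation}\label{eq:warped}
(\tau^2-1)\,dt^2+2(\tau-1)\,d\zeta^2+2(\tau+1)\,d\eta^2 .
\end{equation}
Near each end put $r=e^{-|t|}$ and $q=(\tau-1)/r^2$. By \eqref{eq:ends}, $q$ is a smooth positive function of $r^2$ up to $r=0$, and \eqref{eq:warped} becomes
$$
2q\,(dr^2+r^2d\zeta^2)+q^2\,(r\,dr)^2+2(2+qr^2)\,d\eta^2 .
$$
Viewing $(r,\zeta)$ as polar coordinates, we see that $g_\pm$ extend smoothly over a circle at each end. We thus obtain two metrics on $M=S^2\times S^1$, and $N$ is the complement in $M$ of two circles. The vector fields $\partial_x$ and $\partial_y$ extend smoothly to $M$, and $\partial_\zeta=\partial_x+\partial_y$ vanishes on the two circles.

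\begin{proposition}\label{prop:closed}
The metrics $g_+$ and $g_-$ on $M$ are Hodge isospectral.
\end{proposition}

\begin{proof}[{\bf Proof of Proposition~\ref{prop:closed}}]
By Lemma~\ref{lem:reduction}, it is enough to show that the isomorphisms of Propositions~\ref{prop:functions} and~\ref{prop:curl} (with $E$ trivial), and their inverses, preserve the property of extending smoothly to $M$.

We first give a criterion for this property. Let $\chi$ be a smooth function supported in $(-1,1)$, with $0\le\chi\le1$ and $\chi=1$ near $0$, and put $\chi_j=\chi(t/j)$. Since $\sigma=1\oplus(\text{a }2\times2\text{ block})$, one has
$$
\|d\chi_j\|_{L^2(M)}^2=O(1/j),\qquad \|\Delta\chi_j\|_{L^1(M)}=O(1/j).
$$
Multiplying test functions and test forms by $\chi_j$, and letting $j\to\infty$, we see that a {\it bounded} solution of $\Delta u=\lambda u$ on $N$, and a {\it square-integrable} solution of $*d\alpha=\lambda\alpha$ on $N$, are distributional solutions on $M$. In the second case, with $\lambda\neq0$, the form is coclosed, and so it is an eigenform of the Hodge Laplacian. In both cases the solution is smooth on $M$ by elliptic regularity.

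Next, a multiplier of modulus one preserves all Sobolev norms on each torus $\{t={\rm const}\}$. Hence, by the Sobolev embedding, it preserves the class $\mathcal B_0$ of functions which are bounded together with all their derivatives in $x$ and $y$. It also preserves the class $\mathcal B_1$ of functions for which all of these are $O(e^{-|t|})$. Smooth functions on $M$ belong to $\mathcal B_0$, and those which vanish on the two circles belong to $\mathcal B_1$. This settles the case of Proposition~\ref{prop:functions}.

Now let $\alpha\in C_\lambda(g_+)$ be smooth on $M$, and let $\tilde\alpha$, with components $\tilde A_j$, be its image under \eqref{eq:map}. Near the ends, the squared norm of $\tilde\alpha$ times the volume form equals
$$
\Bigl(|\tilde A_0|^2+\frac{\tau+1}2\,|\tilde A_1+\tilde A_2|^2+\frac{\tau-1}2\,|\tilde A_1-\tilde A_2|^2\Bigr)\,dt\,dx\,dy .
$$
Since $A_1,A_2\in\mathcal B_0$, we have $\tilde A_1,\tilde A_2\in\mathcal B_0$, and as $\tau-1=O(e^{-2|t|})$, the last term is integrable. It remains to show that $\tilde A_1+\tilde A_2$ and $\tilde A_0=-\lambda^{-1}(\partial_x\tilde A_2-\partial_y\tilde A_1)$ belong to $\mathcal B_1$. We treat separately the frequencies with $k+s\neq0$ and those with $k+s=0$.

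The parts of $A_1=\alpha(\partial_x)$ and $A_2=\alpha(\partial_y)$ with $k+s\ne0$ are smooth functions on $M$ with zero average in $\zeta$. They vanish on the two circles, and so they lie in $\mathcal B_1$. The same then holds for the corresponding parts of $\tilde A_1$, $\tilde A_2$, and $\tilde A_0$.

If $k+s=0$, then $\kappa^2=-2ik^2$, so that $b(\kappa)\in i\R$, and $\omega_1=-\omega$ by Lemma~\ref{lem:phase}. On these frequencies \eqref{eq:map} becomes $\tilde A_1=i\omega A_2$, $\tilde A_2=i\omega A_1$, and $\partial_y=-\partial_x$. Therefore, on these frequencies,
$$
\tilde A_1+\tilde A_2=i\omega\,\alpha(\partial_\zeta),\qquad
\tilde A_0=-\lambda^{-1}\partial_x(\tilde A_1+\tilde A_2).
$$
Both lie in $\mathcal B_1$, because $\alpha(\partial_\zeta)$ vanishes on the two circles. Thus $\tilde\alpha$ is square-integrable, and hence smooth on $M$.

The inverse of \eqref{eq:map} is $(\tilde P,\tilde Q)\mapsto(\bar\omega\tilde Q,\bar\omega_1\tilde P)$. Its two multipliers again have modulus one and are opposite when $k+s=0$, so the same argument applies to it.
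\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:psc}}]
Let $\tau_0=\sqrt2$, so that $\rho_0=1$. Take $\phi$ from Lemma~\ref{lem:profile} (with $\xi_0=0$ and $\ell=1$), and put $\phi_L=\chi(t/L)\,\phi$, with $\chi$ as above. Uniformly in $t$,
$$
\cM_\pm\phi_L=\chi(t/L)\,\cM_\pm\phi+O(1/L).
$$
We may therefore fix $L$ and $\delta$ such that
\begin{equation}\label{eq:delta}
\max|\cM_-\phi_L|<\delta<\max|\cM_+\phi_L|.
\end{equation}
For $0<\eps<2/(\delta L)$, choose a smooth positive even function which equals $\eps\delta$ on $[-L,L]$, equals $2/\cosh^2t$ for large $|t|$, and has integral $2$ over $[0,\infty)$. Let $v$ be its second primitive, with $v(0)=v'(0)=0$. Then $v''>0$, $v=\eps\delta t^2/2$ on $[-L,L]$, and $v$ satisfies \eqref{eq:ends}. For small $\eps$, let $g_\pm$ be the conjugate pair associated with $(\tau,i,\eps\phi_L)$, where $\tau^2=1+e^{-v}$. By Proposition~\ref{prop:closed}, these metrics are Hodge isospectral on $S^2\times S^1$.

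For $|t|\ge L$ both metrics are given by \eqref{eq:warped}. Write this metric as $e^{-v}dt^2+e^{2U}d\zeta^2+e^{2V}d\eta^2$, and note that $U+V=-v/2+{\rm const}$. The usual formula for a doubly warped product then gives
$$
R_\pm=-2e^{v}\,(U''+V''-U'V')=e^{v}\Bigl(v''+\frac{(\tau')^2}{2(\tau^2-1)}\Bigr)\ \ge\ e^vv''>0 .
$$
Near the ends $e^vv''$ is a positive constant, so $R_\pm>0$ on the two circles as well.

For $|t|\le L$ we apply Lemma~\ref{lem:variation} with $\psi=-\delta t^2/2$, and obtain
$$
\min_{|t|\le L}R_\pm=\eps\bigl(\delta-\max|\cM_\pm\phi_L|\bigr)+O(\eps^2).
$$
By \eqref{eq:delta}, for small $\eps$ this is positive for $g_-$ and negative for $g_+$. This completes the proof.
\end{proof}

\end{document}
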